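# The optimal Hölder exponent for the porous medium equation with $m$ near 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$, and for all $m$ in an interval $(1,m_n)$, we determine the optimal interior regularity of nonnegative solutions of $u_t=\Delta u^m$. The best Hölder exponent of the pressure is exactly the anomalous exponent of the Aronson–Graveleau focusing solution, and the endpoint estimate holds. Every nonzero blow-up at this rate is a radial focusing solution. No symmetry or nondegeneracy is assumed. We also find the optimal power $\beta$ in the Hamilton-type estimate for $|\nabla u^\beta|$ on manifolds of bounded curvature. The proofs rest on a new monotonicity formula.

## 1. Introduction

Let $u\ge0$ solve $u_t=\Delta u^m$ with $m>1$. Put $\delta=m-1$ and $N=n-1$. The pressure $v=\frac m\delta u^\delta$ satisfies
$$v_t=\delta v\Delta v+|\nabla v|^2. \tag{1}$$

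### Known results

For $n=1$ the pressure is Lipschitz in space (Aronson [3]). For $n\ge2$ it is Hölder continuous with an unspecified exponent (Caffarelli–Friedman [8], DiBenedetto–Friedman [11]). It becomes Lipschitz at large times for compactly supported data [9].

It is not Lipschitz in general. Aronson and Graveleau [5] found radial solutions that fill a hole at time $0$:
$$G_\ell(x,t)=\frac{R^2}{\tau}V\Big(\frac{|x|}R\Big),\qquad \tau=-t,\quad R=\ell\tau^\alpha,\quad \alpha=\frac1{2-\varepsilon}. \tag{2}$$
Here $V=0$ on $[0,1]$, and $G_\ell(x,0)=c_\ell|x|^\varepsilon$. The *focusing exponent* $\varepsilon=\varepsilon(m,n)\in(0,1)$ is determined by a nonlinear eigenvalue problem, and its dependence on $m$ is studied in [4, 6]. Lemma 5 below gives
$$\varepsilon=1-\tfrac{N}{4}\delta+\tfrac{N(N+1)}{16}\delta^2+O(\delta^{5/2}). \tag{3}$$

Radial hole filling is asymptotic to (2) (Angenent–Aronson [1]), so $\varepsilon$ is the natural candidate for the optimal exponent. However, the family (2) undergoes a sequence of symmetry-breaking bifurcations as $m\downarrow1$ [2]. These produce nonradial singularities with their own exponents.

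The optimal Sobolev regularity is known [12], but the optimal Hölder exponent is a long-standing open problem; see [13, 17]. To my knowledge it has not been determined for any $m>1$ and $n\ge2$.

Explicit exponents come from Bernstein's method, which applies when $N\delta^2<1$ (Bénilan [7]; see the account in [13], and [15] for another approach near $m=1$). As in Lemma 8 below, it bounds $v^\gamma|\nabla v|$ when $\gamma(1-\delta\gamma)>N\delta/4$. This gives exponents up to $1-\frac N4\delta+\frac{N^2}{16}\delta^2+O(\delta^3)$, strictly below $\varepsilon$.

Recently Sun and Yang [16] proved a Hamilton-type bound for $|\nabla u^\beta|$ for every $m$, under a lower Ricci bound. Their $\beta$ is large and not explicit, and they leave its optimal value open.

### New results

For every $n\ge2$ there is $m_n>1$ such that the following theorems hold for $1<m<m_n$. Throughout, $\varepsilon$ is the focusing exponent and
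$$\beta=(m-1)/\varepsilon .$$

**Theorem 1 (sharp gradient estimate).** *Let $B_{2R_0}$ be a ball in a complete $n$-manifold, with $|\mathrm{Sec}|\le K_0$ on $B_{2R_0}$. If $0<u\le U$ is a smooth solution on $B_{2R_0}\times(-T_0,0]$, then*
$$\sup_{B_{R_0}\times(-T_0/2,0]}|\nabla u^{\beta}|\le C(m,n)\,U^\beta\Big(\frac1{R_0}+\sqrt{K_0}+\frac{U^{(1-m)/2}}{\sqrt{T_0}}\Big).$$
*The estimate fails on $\mathbb R^n$ for every smaller positive power.*

**Theorem 2 (optimal regularity).** *Let $u\ge0$ be a continuous weak solution on $B_2\times(-2,0]\subset\mathbb R^n\times\mathbb R$, with $v\le1$. Then on $B_1\times(-1,0]$,*
$$|v(x,t)-v(x',t')|\le C(m,n)\big(|x-x'|^{\varepsilon}+|t-t'|^{\varepsilon/(2-\varepsilon)}\big),$$
*and $\|u(\cdot,t)\|_{C^{1/\beta}(B_1)}\le C(m,n)$. None of these three exponents can be increased.*

Here $C^{1/\beta}$ means $C^{j,\sigma}$ with $j+\sigma=1/\beta$ and $0<\sigma\le1$.

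**Theorem 3 (the worst singularity is radial).** *In Theorem 2, suppose that $v(0,0)=0$. As $\lambda\downarrow0$, the rescalings $\lambda^{-\varepsilon}v(\lambda x,\lambda^{2-\varepsilon}t)$ are precompact in $C_{\rm loc}(\mathbb R^n\times(-\infty,0])$. Every limit is either $0$ or one of the solutions $G_\ell$.*

In particular, every nonradial self-similar hole-filling solution has exponent strictly larger than $\varepsilon$.

The number $m_n$ is not computed, and the problem remains open for larger $m$. Theorem 1 also uses a two-sided curvature bound, where [16] needs only a lower Ricci bound.

### Method

Fix a time $T$. At each point, the values of $v$ and $\nabla v$ select a unique translate of a solution (2) that focuses at time $T$. We prove that a weighted integral of a high power of its amplitude $\ell$ is nonincreasing.

The weight is designed so that all error terms linear in the deviation from (2) cancel exactly. Smallness of $\delta$ is used to construct the weight and to give the remaining quadratic terms a sign. It causes no loss in the exponent.

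In §§2–4, the constants $C$, $c$ and those in $O(\cdot)$ depend only on $n$, and $\delta$ is small in terms of $n$.

## 2. The focusing profile

We construct the profile directly, because we need bounds that are uniform in $\delta$. For continuous $f$ on $(0,1)$ put
$$\|f\|_*=\sup_z\frac{|f(z)|}{|2z-1|+\sqrt\delta}.$$

**Lemma 4.** *Let $\mu,\zeta$ be continuous on $(0,1)$, with $\mu=2z-1+O(\delta)$, $0\le\zeta\le C$, and $\zeta\ge c$ on $[\frac13,\frac23]$. There is a linear map $f\mapsto(E,K)$, with $K\in\mathbb R$, such that*
$$\delta z^2(1-z)E'=\mu E+f-K\zeta,\qquad \|E\|_\infty+\delta^{-1/2}|K|\le C\|f\|_* .$$
*If $f=\zeta$, then $K=1$.*

*Proof.* Set
$$\psi=\exp\Big(-\int_{1/2}^z\frac{\mu(s)\,ds}{\delta s^2(1-s)}\Big),\qquad d\mathsf m=\frac{\psi\,dz}{\delta z^2(1-z)}.$$
Then $\psi\to0$ at both ends. On the interval $|z-\frac12|\le\sqrt\delta$ we have $\psi\asymp1$, and this interval has $\mathsf m$-measure $\asymp\delta^{-1/2}$. On either side of it, $\psi$ is monotone and $(|2z-1|+\sqrt\delta)\,d\mathsf m\le C|d\psi|$. So the $\mathsf m$-integral of $|2z-1|+\sqrt\delta$ between $z$ and the nearer endpoint is at most $C\psi(z)$.

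Take $K=\int f\,d\mathsf m/\int\zeta\,d\mathsf m$ and
$$\psi E=\int_0^z(f-K\zeta)\,d\mathsf m=-\int_z^1(f-K\zeta)\,d\mathsf m .$$
The bounds follow. ∎

The function (2) solves (1) in its positivity set when
$$\delta V(V''+NV'/r)+V'^2=\alpha(rV'-\varepsilon V).\tag{4}$$
A dot will denote $r\partial_r$. Define
$$y=\frac V{rV'},\qquad z=\frac{V'}{\alpha r},\qquad b=\frac{rV''}{V'},\qquad q=1-2yb,\qquad \Lambda=\frac1{\delta yz}.$$

**Lemma 5.** *There are $\varepsilon$ satisfying (3) and a solution $V$ of (4) on $(1,\infty)$ such that $V(1)=0$, $V'(1)=\alpha$, and $r^{-\varepsilon}V$ has a positive limit at infinity. The variable $z$ decreases from $1$ to $0$, and*
$$b=O(\delta),\qquad y=(1-z)(1+O(\delta)),\qquad y\dot b=O(1),\qquad \dot q=O(1).\tag{5}$$
*Moreover,*
$$\dot q=(N+\Lambda)(1-2y)-q\,[\Lambda(2z-1)+2b+N].\tag{6}$$

*Proof.* The definitions give $\dot z=-z(1-b)$ and $\dot y=1-y-yb$. Equation (4) and its derivative become
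$$y=\frac{1-z}{\varepsilon+\delta z(b+N)},\tag{7}$$
$$\delta z\,[y\dot b+(b+N)(1-y-yb)]=1-\varepsilon-b(1-2\varepsilon y).\tag{8}$$
Conversely, let $b(z)$ be a small solution of (8), with $y$ defined by (7) and the dot read as $-z(1-b)\partial_z$. Differentiating (7) gives $\dot y=1-y-yb$. Define $r(z)$ by $\dot r=r$ and $r(1)=1$. Then $V=\alpha r^2yz$ solves (4), with the stated data at $r=1$.

Substitute
$$b=\delta\big(-\tfrac N4(2z+1)+E\big),\qquad 1-\varepsilon=\delta\big(\tfrac N4+K\big).$$
Then (8) takes the form
$$\delta z^2(1-z)E'=(2z-1)E-K+\delta\,\mathcal R(z,E,K,\delta).$$
The function $\mathcal R$ is smooth for $z\in[0,1]$, $|E|,|K|\le1$ and small $\delta\ge0$. Expanding at $z=\frac12$ gives $\mathcal R(\frac12,0,0,0)=-N(N+1)/16$.

Apply Lemma 4 with $\zeta=1$. Since $\|f\|_*\le\delta^{-1/2}\|f\|_\infty$, we obtain a contraction on $\{\|E\|_\infty,|K|\le1\}$. Its fixed point has $E=O(\sqrt\delta)$ and $K=O(\delta)$. Hence $\|\mathcal R-\mathcal R(\frac12,0,0,0)\|_*\le C$, and so
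$$K=-\tfrac{N(N+1)}{16}\delta+O(\delta^{3/2}).$$
This proves (3) and the first two bounds in (5).

Put $B=b+1-\varepsilon$. By (7) and (8), $\dot B=\Lambda(B+O(\delta z))$. Since $B$ is bounded, integrating from $r=\infty$ gives $B=O(\delta z)$. This yields $y\dot b=O(1)$ and $\dot q=O(1)$. It also shows that $r^{1-\varepsilon}V'$ has a positive limit.

Finally, (8) gives $\dot q=2N\dot y+\Lambda(1-2y)+\Lambda q(2\varepsilon y-1)$. Insert $2\dot y=1-2y+q$ and, from (7), $2\varepsilon y-1=1-2z-2(b+N)/\Lambda$. This gives (6). ∎

Extended by zero, $V$ defines the Aronson–Graveleau solution (2). It is a weak solution because the flux $u\nabla v$ vanishes continuously at the interface.

## 3. Coordinates and weights

Regard (2) as a function $G(r,\ell,\tau)$ on $r>R=\ell\tau^\alpha$. The ratio $G/(\tau G_r^2)=y/(\alpha z)$ has logarithmic derivative $q/y>0$ with respect to $\log r$, and it ranges over $(0,\infty)$. So the equations
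$$v=G(r,\ell,\tau),\qquad g=G_r(r,\ell,\tau)$$
define a smooth change of variables from $(r,\ell,\tau)$ onto all $(v,g,\tau)\in(0,\infty)^3$.

We evaluate $y,z,b,q,\Lambda$ at $r/R$. With $a=\delta v$,
$$y=\frac v{rg},\qquad z=\frac{g\tau}{\alpha r},\qquad \frac\alpha\tau=\Lambda\frac a{r^2}.$$

For a function $f$ of these variables, $f_r$ is the derivative at fixed $(\ell,\tau)$. Put
$$f^*=f_r+\frac Nrf,\qquad f^\sharp=g\,\partial_gf\quad\text{at fixed }(v,\tau).$$
Then $f_r=gf_v+\frac brf^\sharp$. If $f$ is homogeneous of degree $i$ in $(r,\ell)$, then
$$qf^\sharp=if-2y\dot f.\tag{9}$$
Indeed, the vector field $r\partial_r+\ell\partial_\ell-2yr\partial_r$ annihilates $v$ and sends $g$ to $qg$. In particular
$$s:=r^\sharp=(1-2y)r/q .$$

Fix a smooth $\zeta(z)\in[0,1]$, supported in $[\frac14,\frac34]$ and equal to $1$ on $[\frac13,\frac23]$. Set
$$k=\delta^{-3/2},\qquad L=k+\frac2{\delta z},\qquad M=\ell^kR^{-n}M_0(r/R),$$
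where $M_0>0$ solves $\dot M_0/M_0=\Lambda(2z-1)+2b$. By (6),
$$(qM)^*=(N+\Lambda)\,qsM/r^2.\tag{10}$$
Also
$$r\partial_r\log\frac{M}{v^{1/\delta}}=-\frac{1-z}{\delta yz}+2b=-\frac{1+O(\delta)}{\delta z}.\tag{11}$$
Integrating (11) gives
$$M_0\le C(\delta,j,n)\,y^{1/\delta}z^j\qquad\text{for every }j.\tag{12}$$

Write $f_1\simeq f_2$ if $f_1/f_2=1+O(\sqrt\delta)$.

**Lemma 6.** *There are a constant $K=O(1/k)$ and smooth functions $w>0$ and $\omega$, with $w/M$ and $\omega/(aM)$ depending only on $z$, such that the following holds. Put*
$$\phi=NK\zeta M,\qquad\kappa=\phi/r,\qquad\chi=\omega-aw^\sharp.$$
*Then*
$$\frac\alpha\tau(w^\sharp-w)+\frac N{r^2}\omega=\frac\alpha\tau(qM+\kappa s),\tag{13}$$
$$\omega_r+\frac{n-3}r\omega-\frac{\alpha r}\tau w=\frac\alpha\tau\Big(qsM+\frac{r^2}N\kappa\Big),\tag{14}$$
$$w_r-(w^\sharp)^*=-\frac{\alpha}{a\tau}qsM+\kappa-(\kappa s)^*.\tag{15}$$
*Moreover, $w\simeq M/L$, $\;r\partial_r\log(w/M)=O(1)$, and*
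$$w^\sharp\simeq Lw,\qquad w^{\sharp\sharp}\simeq L^2w,\qquad |\chi|+L^{-1}|\chi^\sharp|\le C\delta^{-1/2}aw.\tag{16}$$

*Proof.* Apply $*$ to (13) and use (14) and (10). This gives (15), so it suffices to solve (13) and (14).

Write $w=\hat wM$ and $\omega=a(q+zE)M$. By (10), equation (14) is equivalent to
$$\delta yz\dot E+\big[2z-1+\delta z(1+y(3b+n-4))\big]E=\frac{\hat w+K\zeta}z+\delta(2y-1)(Ny+q).\tag{17}$$
Equation (13) says that
$$w^\sharp=(\hat w+q+\sigma)M,\qquad \sigma=-N\delta yz(q+zE)+NK\zeta\,\frac{1-2y}q.$$
Put $\partial=-2y\,r\partial_r$. By (9), this is equivalent to
$$\partial\hat w+L_0\hat w=P,\qquad P=q(q+\sigma),\qquad L_0=L-\frac4\delta-n-2+q\simeq L.\tag{18}$$

The vector field $\partial=2yz(1-b)\partial_z$ is complete on $(0,1)$. Variation of constants therefore gives the following comparison rule.

> If $\psi>0$, $\partial\log\psi=O(1)$, and $f$ is bounded with $|\partial f+L_0f|\le L\psi$, then $|f|\le2\psi$.

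The rule applies to constant multiples of $1/L$ and of $y/L^2$.

*Existence.* Suppose $\|L\hat w\|_\infty\le2$. Considering $z\le\frac14$ and $z\ge\frac14$ separately shows that $\|1/(zL)\|_*\le C\delta$. Also $\|2y-1\|_*\le C$. Since $\delta yz\dot E=-(1+O(\delta))\,\delta z^2(1-z)E'$, Lemma 4 solves (17) with
$$E=O(\delta),\qquad K=O(\delta^{3/2}).$$
Then $P=1+O(\delta)$, and the comparison rule shows that the bounded solution of (18) is $\simeq1/L$. The resulting affine map on $L\hat w$ has Lipschitz constant $O(\delta)$ in the supremum norm. Its fixed point solves (17) and (18).

*Derivatives.* Equation (17) gives $yz\dot E=O(1)$. Hence
$$\sigma=O(\delta z),\qquad\dot\sigma=O(\delta),\qquad\dot P=O(1),\qquad\dot L_0=O(L).$$
So $f=\hat w-P/L_0$ satisfies $\partial f+L_0f=O(y/L)$, and therefore $f=O(y/L^2)$. Since $2y\dot{\hat w}=L_0f$, we get $\dot{\hat w}=O(1/L)$.

By (9), $M^\sharp=(L_0+q)M/q\simeq LM$. The assertions about $w$, $w^\sharp$ and $w^{\sharp\sharp}$ follow.

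Finally, $\hat\chi=\chi/(aM)=zE-\hat w-\sigma$ satisfies $\hat\chi=O(\delta z)$ and $y\dot{\hat\chi}=O(1)$. Since $\delta zL\le C\delta^{-1/2}$, this proves the last bound in (16). ∎

## 4. The monotonicity formula

Let $v>0$ be a smooth solution of (1) on an open subset of $\mathbb R^n\times(-\infty,T)$. Put $\tau=T-t$, $p=\nabla v$ and $g=|p|$. Where $g>0$, evaluate the functions of §3 at $(v,g,\tau)$. Note that $r$ is now a function of the solution, and in general $r\ne|x|$.

Set
$$\nu=\frac pg,\qquad \Pi=I-\nu\otimes\nu,\qquad H=\frac{\nabla^2v}g-\frac{\Pi+b\,\nu\otimes\nu}r,\qquad X=\frac xr-\nu,\qquad S=X\cdot\nu.$$
Both $H$ and $X$ vanish when $v=G_\ell(x,t-T)$. With $A=\delta^{-5/4}$, define
$$\Upsilon=(1+A|X|^2)^{-n},\qquad\bar\Upsilon=(1+A|X|^2)^{-n-1},\qquad \varrho^2=\frac{A|X|^2}{1+A|X|^2},$$
$$\mathcal D^2=r^2\big(L^2|H\nu|^2+L|H|^2\big),\qquad \mathcal G^2=\Lambda\varrho^2 .$$
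Our density is
$$F=w\Upsilon+\phi S\bar\Upsilon .$$
Since $\phi=O(w)$ and $|X|\bar\Upsilon\le A^{-1/2}\varrho\Upsilon$, we have $F\simeq w\Upsilon>0$.

**Proposition 7.** *There is a vector field $J=J(x,\tau,v,\nabla v,\nabla^2v)$, orthogonally equivariant and affine in $\nabla^2v$, such that on $\{g>0\}$*
$$\partial_tF-\operatorname{div}J\le-c\,\frac a{r^2}F\,(\mathcal D^2+\mathcal G^2),\qquad |J|\le C\,\frac arF\,(\Lambda+\mathcal D).$$

The proof occupies the rest of this section.

### Step 0. Differentiation rules

Write
$$\xi=H\nu,\quad \xi_\nu=\xi\cdot\nu,\quad \xi'=\Pi\xi,\quad H'=\Pi H\Pi,\quad h=\operatorname{tr}H',\quad e=a\operatorname{tr}H=a(\xi_\nu+h).$$
We constantly use $r|\xi|\le\mathcal D/L$ and $r|H|\le\mathcal D/\sqrt L$.

For $f=f(v,g,\tau)$, the chain rule gives
$$\nabla f=f_r\nu+f^\sharp\xi,\qquad \nabla\nu=\Pi/r+\Pi H,\qquad \operatorname{div}(f\nu)=f^*+f^\sharp\xi_\nu+fh,\tag{19}$$
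and
$$r\nabla X=-X\otimes\nu+O\big((1+|X|)\,r|H|\big).\tag{20}$$
By (5), (9) and Lemma 6, the quantities $\nu$, $s/r$ and $\phi/w$ are $O(1)$, and their gradients are $O(r^{-1}+|H|)$.

Equations (1) and (4) give $v_t=\frac\alpha\tau(rg-\varepsilon v)+ge$. Let $D_t=\partial_t-\frac{\alpha r}\tau\,\nu\cdot\nabla$. Then
$$D_tv=-\frac\alpha\tau\varepsilon v+ge,\qquad D_tp=\frac\alpha\tau(1-\varepsilon)p+Z,\qquad Z:=\nabla(ge)+\frac\alpha\tau gs\,\xi .$$

Say that $\Phi(x,\tau,v,p)$ has *weight* $d$ if it is multiplied by $\lambda^d$ under
$$(x,\tau,v,p)\mapsto(\lambda x,\lambda^{1/\alpha}\tau,\lambda^\varepsilon v,\lambda^{\varepsilon-1}p).$$
Thus $\ell$, $X$ and $\nu$ have weight $0$, while $w$ and $\phi$ have weight $-n$. Euler's relation gives
$$D_t\Phi=\frac\alpha\tau\big(-d\,\Phi+rX\cdot\Phi_x\big)+ge\,\Phi_v+\Phi_p\cdot Z.\tag{21}$$

For a density $f$ with flux $J$, put $\tilde J=J-\frac{\alpha r}\tau f\nu$. Then for any function $\Psi$,
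$$\partial_t(f\Psi)-\operatorname{div}(\Psi J)=\Psi(\partial_tf-\operatorname{div}J)+fD_t\Psi-\tilde J\cdot\nabla\Psi.\tag{22}$$

### Step 1. A divergence identity

Let $f(v,g,\tau)$ have weight $-n$, and let $o(v,g,\tau)$ be arbitrary. Put $\chi_o=o-af^\sharp$ and
$$J[f,o]=\frac{\alpha r}\tau f\nu+f^\sharp e\nu-o\,(h\nu-\xi')=\frac{\alpha r}\tau f\nu+af^\sharp\xi-\chi_o(h\nu-\xi').$$
We claim that
$$\partial_tf-\operatorname{div}J[f,o]=\mathcal L[f,o]-\mathcal Q[f,o],\tag{23}$$
where
$$\mathcal L=\big(f_r-(f^\sharp)^*\big)e+\Big(\frac\alpha\tau(f^\sharp-f)+\frac N{r^2}o\Big)s\xi_\nu+\Big(o_r+\frac{n-3}ro-\frac{\alpha r}\tau f\Big)h,$$
$$\mathcal Q=a(f^{\sharp\sharp}-f^\sharp)\xi_\nu^2+o^\sharp|\xi'|^2+o|H'|^2-\chi_o^\sharp\xi_\nu h-\chi_oh^2 .$$

Indeed, (21) and $\operatorname{div}(r\nu)=n+s\xi_\nu+rh$ give
$$\partial_tf-\operatorname{div}\Big(\frac{\alpha r}\tau f\nu\Big)=gef_v+\frac{f^\sharp}g\,\nu\cdot\nabla(ge)+\frac\alpha\tau\big[(f^\sharp-f)s\xi_\nu-rfh\big].$$
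By (19), the first two terms on the right equal
$$\operatorname{div}(f^\sharp e\nu)+\big(f_r-(f^\sharp)^*\big)e-e\big[(f^{\sharp\sharp}-f^\sharp)\xi_\nu+f^\sharp h\big].$$
Next, subtract $\operatorname{div}(N\nu/r)$ from the classical identity
$$\operatorname{div}\big((\operatorname{div}\nu)\nu-\nabla_\nu\nu\big)=(\operatorname{div}\nu)^2-\operatorname{tr}\big((\nabla\nu)^2\big).$$
Together with (19), this gives
$$\operatorname{div}\big(o(h\nu-\xi')\big)=\Big(o_r+\frac{n-3}ro\Big)h+\frac N{r^2}os\xi_\nu+o\,(h^2-|H'|^2)+o^\sharp(\xi_\nu h-|\xi'|^2).$$
Adding these identities proves (23).

### Step 2. The main term

Let $J_0,\mathcal L_0,\mathcal Q_0$ correspond to $(f,o)=(w,\omega)$. Since $\delta^{-1/2}\le\delta^{1/4}\sqrt L$, the bounds (16) give
$$\mathcal Q_0\ge c\,\frac{aw}{r^2}\mathcal D^2,\qquad |\tilde J_0|\le C\,\frac{aw}r\mathcal D.\tag{24}$$
Insert (13)–(15) into $\mathcal L_0$. The terms containing $qsM$ cancel, leaving
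$$\mathcal L_0=\big(\kappa-(\kappa s)^*\big)e+\frac\alpha\tau\kappa\Big(s^2\xi_\nu+\frac{r^2}Nh\Big).\tag{25}$$

This is supported where $\frac14\le z\le\frac34$. There $\Lambda\asymp\delta^{-1}$, $L\asymp k$, and
$$|\phi|+\frac{|\phi^\sharp|}L+\frac{|\phi^{\sharp\sharp}|}{L^2}+\delta r|\phi_r|+\frac{\delta r|(\phi^\sharp)_r|}L\le Cw.\tag{26}$$
In particular,
$$|\mathcal L_0|\le C\delta^{-1/4}\,\frac{aw}{r^2}\,\mathcal D.\tag{27}$$

### Step 3. Cancelling the linear term

In this step we work where $\frac14\le z\le\frac34$. The sign $\equiv$ means equality up to $O(\mathcal E)$, where
$$\mathcal E=\frac{aw}{r^2}\Big[\delta^{-1}|X|\mathcal D+\big(|X|+L^{-1/2}\big)\mathcal D^2\Big].$$
We construct a flux $J_1$ for the density $\phi S$ such that
$$\partial_t(\phi S)-\operatorname{div}J_1\equiv-\mathcal L_0,\qquad |\tilde J_1|\le C\frac{aw}r\Big[\delta^{-1}|X|+\big(|X|+L^{-1/2}\big)\mathcal D\Big].\tag{28}$$

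Apply (23) with $(f,o)=(\phi,a\phi^\sharp)$, and call the flux $J_\phi$. The total coefficient of $h$ in $\mathcal L$ is
$$a\phi_r+\Big(a_r-\frac{2a}r\Big)\phi^\sharp-\frac{\alpha r}\tau\phi=O(Law/r),$$
and that of $\xi_\nu$ is $O(\delta^{-1}Law/r)$. Hence
$$|\mathcal L|\le C\delta^{-1}\frac{aw}{r^2}\mathcal D,\qquad |\mathcal Q|\le C\frac{aw}{r^2}\mathcal D^2,\qquad |\tilde J_\phi|\le C\frac{aw}r\mathcal D.$$
By (20) and (22),
$$\partial_t(\phi S)-\operatorname{div}(SJ_\phi)\equiv\phi D_tS .\tag{29}$$

Since $S=x\cdot\nu/r-1$,
$$rgS_v=-(1+S)\Big(1-\frac{bs}r\Big),\qquad gS_p=-\frac sr\nu+W_0,\qquad W_0=\Pi X-S\frac sr\nu .$$
Here $|W_0|\le C|X|$ and $r|\nabla W_0|\le C|X|+C(1+|X|)r|H|$. So (21) gives
$$\phi D_tS\equiv\frac\alpha\tau\phi S-\kappa\Big(1-\frac{bs}r\Big)e-\frac\alpha\tau\kappa s^2\xi_\nu+\phi S_p\cdot\nabla(ge).$$
By (19) and (26), the last term satisfies
$$\phi S_p\cdot\nabla(ge)-\operatorname{div}(ge\,\phi S_p)=ge\operatorname{div}\Big(\frac{\kappa s\,\nu-\phi W_0}g\Big)\equiv\Big((\kappa s)^*-\frac br\kappa s\Big)e .$$
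For the first term, use $\Pi x=r\Pi X$ and $\operatorname{div}(\Pi x)=-NS-(1+S)rh-rX\cdot\xi'$. These give
$$\frac\alpha\tau\phi S\equiv-\operatorname{div}\Big(\frac{\alpha\phi}{N\tau}\Pi x\Big)-\frac\alpha\tau\frac{r^2}N\kappa h .$$
Insert these three relations into (29) and compare with (25). We obtain (28) with
$$J_1=SJ_\phi+ge\,\phi S_p-\frac{\alpha\phi}{N\tau}\Pi x .$$

### Step 4. The factors $\Upsilon$ and $\bar\Upsilon$

Call a term *negligible* if it is $O(\delta^{1/8})\,\frac{aw}{r^2}\Upsilon(\mathcal D^2+\mathcal G^2)$. The definitions give
$$\sqrt{A/L}\le\delta^{1/8},\qquad \varrho\le C\sqrt\delta\,\mathcal G,\qquad \frac{\varrho}{\delta z}\le C\sqrt L\,\mathcal G,\qquad \delta^{-1}|X|\bar\Upsilon\le C\delta^{1/8}\mathcal G\Upsilon.\tag{30}$$
By (22), (28) and $\Upsilon-\bar\Upsilon=\varrho^2\Upsilon$,
$$\begin{aligned}\partial_tF-\operatorname{div}(\Upsilon J_0+\bar\Upsilon J_1)={}&-\Upsilon\mathcal Q_0+wD_t\Upsilon+\phi SD_t\bar\Upsilon\\&+\varrho^2\Upsilon\mathcal L_0+O(\bar\Upsilon\mathcal E)-\tilde J_0\cdot\nabla\Upsilon-\tilde J_1\cdot\nabla\bar\Upsilon .\end{aligned}\tag{31}$$
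By (20), both $r|\nabla\log\Upsilon|$ and $r|\nabla\log\bar\Upsilon|$ are at most $C(\varrho+\sqrt{A/L}\,\mathcal D)$. So (24), (27), (28) and (30) show that the second line of (31) is negligible.

Now apply (21) to $\Upsilon$ and $\bar\Upsilon$. We have $X\cdot\Upsilon_X=-2n\varrho^2\Upsilon$ and
$$gX_p=-\Pi-\frac sr(X+\nu)\otimes\nu,\qquad rgX_v=-\Big(1-\frac{bs}r\Big)(X+\nu).$$
Also $(1+|X|)|\Upsilon_X|\le C\sqrt A\,\varrho\Upsilon$, and likewise for $\bar\Upsilon$. Hence, up to negligible terms,
$$wD_t\Upsilon+\phi SD_t\bar\Upsilon=-2n\frac{aw}{r^2}\Upsilon\mathcal G^2+\frac wg\,W\cdot Z,\qquad W=g\Upsilon_p+\frac\phi wS\,g\bar\Upsilon_p .\tag{32}$$
As a function of $(X,\nu,z)$, the vector $W$ satisfies $|W_X|\le C\Upsilon A(1+|X|)/(1+A|X|^2)$. By Step 0,
$$|W|\le C\sqrt A\,\varrho\Upsilon,\qquad r|\nabla W|\le C\big(\sqrt A\,\varrho+A\,r|H|\big)\Upsilon .\tag{33}$$

It remains to treat $W\cdot Z$. For this we use the pressureless Navier–Stokes form of the equation for $\nabla v$; compare the estimates of Mellet and Vasseur [14]. Put
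$$\bar u=v^{1/\delta},\qquad \Sigma=\frac1m\big(H+\delta(\operatorname{tr}H)I\big).$$
Since $\nabla(a\bar u)=m\bar up$,
$$\bar u^{-1}\operatorname{div}(a\bar ug\Sigma)=\nabla(ge)+g^2\xi+\frac am\big(\operatorname{div}(gH)-\nabla\operatorname{tr}(gH)\big).$$

The operator $\operatorname{div}-\nabla\operatorname{tr}$ annihilates Hessians. Apply it to $\frac gr(\Pi+b\,\nu\otimes\nu)$ using (19). The terms without $H$ cancel, because this tensor is a Hessian when $v=G_\ell$. The remaining terms are $O(g|H|/r)$, because $b^\sharp=-2y\dot b/q=O(1)$.

Also, by (5),
$$\frac{\alpha s}\tau-g=g\,\frac{1-2y-qz}{qz}=O\Big(\frac{gy}z\Big)=O\Big(\frac a{r\delta z}\Big).$$
Therefore
$$Z=\bar u^{-1}\operatorname{div}(a\bar ug\Sigma)+\frac{ag}r\,O\Big(|H|+\frac{|\xi|}{\delta z}\Big),$$
and so
$$\frac wgW\cdot Z-\operatorname{div}(aw\Sigma W)=-aw\,\Sigma:\nabla W-aw\,W\cdot\Sigma\,\nabla\log\frac w{\bar ug}+\frac{aw}r|W|\,O\Big(|H|+\frac{|\xi|}{\delta z}\Big).$$

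By (11) and Lemma 6,
$$r\nabla\log\frac w{\bar ug}=O\Big(\frac1{\delta z}\Big)\nu+O(\mathcal D).$$
Moreover $r|\Sigma\nu|\le C(L^{-1}+\delta L^{-1/2})\mathcal D$. With (33), this bounds $\big|\frac wgW\cdot Z-\operatorname{div}(aw\Sigma W)\big|$ by
$$C\frac{aw}{r^2}\Upsilon\Big[\frac AL\mathcal D^2+\sqrt{\frac AL}\,\varrho\,\mathcal D(1+\mathcal D)+\frac{\sqrt A\,\varrho}{\delta z}\Big(\frac1L+\frac\delta{\sqrt L}\Big)\mathcal D\Big].$$
This is negligible, by (30) and $\delta\sqrt A=\delta^{3/8}$.

Set
$$J=\Upsilon J_0+\bar\Upsilon J_1+aw\Sigma W .$$
For small $\delta$, the relations (24), (31) and (32) give the differential inequality. The bound on $J$ follows from (24), (28) and (33). This proves Proposition 7. ∎

## 5. The gradient estimate

From now on, $C$ and $c$ may also depend on $m$.

Fix the point $(x_1,t_1)$ at which the gradient is to be estimated, and translate so that $t_1=0$. Pull back by $\exp_{x_1}$. Take
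$$c\min\{R_0,\ K_0^{-1/2},\ (U^\delta T_0)^{1/2}\}$$
as the unit of length, divide $v$ by $\frac m\delta U^\delta$, and rescale time so that (1) is preserved.

By the standard injectivity radius estimate [10] for the pulled-back metric, we may then assume:

- $0<v\le1$ on $B_4\times[-4,0]$, where $B_\rho=B_\rho(x_1)$;
- on $B_4$, $|\mathrm{Sec}|\le1/100$ and the injectivity radius is at least $4$.

The estimate of Theorem 1 reduces to
$$|\nabla v|\le Cv^{1-1/\varepsilon}\qquad\text{at }(x_1,0).\tag{34}$$

We begin with a local form of Bénilan's estimate.

**Lemma 8.** *Let $\gamma=N\delta/4+\delta^2$. Then $v^\gamma g\le C$ on $B_3\times[-3,0]$.*

*Proof.* Let $\mathcal P=\partial_t-a\Delta-2\nabla v\cdot\nabla$. Then $\mathcal P\log v=-(1-\delta)g^2/v$. Bochner's formula and the inequality $|\nabla^2v|^2\ge|\nabla g|^2+(\Delta v-\nu\cdot\nabla g)^2/N$ give
$$\mathcal P\log g\le\delta\,\nu\cdot\nabla g+a|\nabla\log g|^2+\frac{N\delta}4\frac{g^2}v+C .$$
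Let $\eta$ be a standard space-time cutoff. At a positive maximum of $\eta v^\gamma g$ we have $\nabla\log g=-\gamma\nabla v/v-\nabla\eta/\eta$. Hence at that point
$$0\le\Big(\frac{N\delta}4-\gamma+\delta\gamma^2\Big)\frac{g^2}v+C\Big(\frac g\eta+\frac1{\eta^2}\Big).$$
The first bracket is at most $-\delta^2/2$, and $v\le1$. So $\eta g\le C$ there. ∎

**Lemma 9.** *Let $x_*\in B_2$, $T\in[-1,1]$ and $d=\operatorname{dist}(\cdot,x_*)$. Define $F$ with the vector field $d\nabla d$ in place of $x$, and set $F=0$ where $g=0$. Then for $t\in[-2,0]$ with $t<T$,*
$$\int_{B_{1/2}(x_*)}F(\cdot,t)+\int_{-2}^t\int_{B_{1/2}(x_*)\cap\{g>0\}}\frac a{r^2}F(\mathcal D^2+\mathcal G^2)\le C .$$

*Proof.* Proposition 7 is a pointwise algebraic inequality in $x$, $\tau$ and the spatial 3-jet of $v$. On a manifold, the chain-rule expansion of $\partial_tF-\operatorname{div}J$ differs from the Euclidean one in two ways.

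First, $\nabla(d\nabla d)=I+O(d^2)$. The formula for $J$ gives $|\partial_xJ|\le C\frac a{r^2}F(\Lambda+\mathcal D)$.

Second, $\nabla^3v$ differs from its symmetrization by $O(g)$. Its coefficients are bounded by $CaLF/g$.

The additional error is therefore at most
$$C\frac a{r^2}F\big[d^2(\Lambda+\mathcal D)+r^2L\big].$$

Multiply the inequality by $\eta^2$, where $\eta$ is a spatial cutoff supported in $B_1(x_*)$ and equal to $1$ on $B_{1/2}(x_*)$. Integrate, and use Young's inequality together with $1\le L\le C\Lambda$ and $a\Lambda/r^2=\alpha/\tau$. We get
$$\frac d{dt}\int\eta^2F+c\int\eta^2\frac a{r^2}F(\mathcal D^2+\mathcal G^2)\le\frac C\tau\int_{B_1(x_*)}F\,(d+r)^2.\tag{35}$$
The set $\{g=0\}$ contributes no boundary term. Indeed, for a fixed positive solution and $\tau>0$, we have $z\asymp g^2$ as $g\to0$. By (12), $F$ and $J$ then vanish faster than any power of $g$. So one may insert a cutoff in $g$ and remove it.

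We now bound the right side of (35). Since $v\ge yg^2\tau$ and $y\tau\le C$, Lemma 8 gives $g\le C(y\tau)^{-\gamma}$. Thus
$$r\le C\tau^{1-\gamma}y^{-\gamma}z^{-1}.$$
Also $w\le r^{k-n}\tau^{-\alpha k}M_0$, and $(k+1)\gamma\le1/\delta$. By (12),
$$r^iw\le C\tau^{(1-\gamma)(k-n+i)-\alpha k}\qquad(0\le i\le n+1).$$

Taking $i=0$ bounds $F$ at $t=-2$, where $1\le\tau\le3$.

By (3), $1-\alpha-\gamma=O(\delta^2)$. So for $i=n+1$ the exponent is $1+O(\sqrt\delta)\ge\frac12$. Since $\Upsilon\le C(1+d/r)^{-n-1}$,
$$F(d+r)^2\le Cwr^{n+1}d^{1-n}\le C\tau^{1/2}d^{1-n}.$$
The right side of (35) is therefore at most $C\tau^{-1/2}$, which is integrable in time. ∎

**Proposition 10.** *Let $\theta=v(x_1,0)$ and $\rho=\theta^{1/\varepsilon}$. Then*
$$\theta/4\le v\le4\theta\qquad\text{on }B_{c\rho}\times[-c\rho^2/\theta,\,0].$$

*Proof.* Fix $t\in[-1,0]$. For $\lambda\ge\theta/\rho$, let
$$E_\lambda=\{\theta/8\le v(\cdot,t)\le8\theta,\ \ \lambda\le g(\cdot,t)\le2\lambda\}.$$
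Choose $T$ so that $\tau=\theta/\lambda^2\le1$, and put $r_\lambda=\theta/\lambda\le\rho$.

On $E_\lambda$ we have $v/(g^2\tau)\asymp1$. Hence $r\asymp R\asymp r_\lambda$ there, and
$$\ell\asymp r_\lambda\tau^{-\alpha}=(\lambda\rho/\theta)^{\alpha\varepsilon}.$$
On $E_\lambda\cap B_{r_\lambda/2}(x_*)$ we also have $|X|\le C$, so
$$F\ge c\,(\lambda\rho/\theta)^{k\alpha\varepsilon}r_\lambda^{-n}.$$
Cover $B_\rho$ by $C(\rho/r_\lambda)^n$ such balls and apply Lemma 9 to each. This gives
$$|E_\lambda\cap B_\rho|\le C(\lambda\rho/\theta)^{-k\alpha\varepsilon}\rho^n .$$

Let $\bar v$ be the truncation of $v$ to $[\theta/8,8\theta]$. Since $k\alpha\varepsilon>2n$, summing over dyadic $\lambda$ gives
$$\int_{B_\rho}|\nabla\bar v(\cdot,t)|^{2n}\le C(\theta/\rho)^{2n}\rho^n.$$
By Morrey's inequality there is $c_1>0$ such that
$$|\bar v(x,t)-\bar v(x_1,t)|\le\theta/10\qquad\text{on }B_{c_1\rho}\times[-1,0].$$

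Let $[t_2,0]\subset[-1,0]$ be the maximal interval on which $v(x_1,t)\in[\theta/2,2\theta]$. On this interval, $v=\bar v$ in $B_{c_1\rho}$.

Choose $\varphi\ge0$ supported in $B_{c_1\rho}$, with $\int\varphi=1$ and $\int|\Delta\varphi|\le C\rho^{-2}$. Put $I(t)=\int v^{1/\delta}\varphi$. Since $\partial_tv^{1/\delta}=\frac\delta m\Delta v^{1+1/\delta}$,
$$|I'|\le C\theta^{1+1/\delta}\rho^{-2}\qquad\text{on }[t_2,0].$$
Now $I(0)^\delta\in[0.9\,\theta,1.1\,\theta]$. If $t_2>-1$, then $I(t_2)^\delta\le0.6\,\theta$ or $I(t_2)^\delta\ge1.9\,\theta$, and hence $|t_2|\ge c\rho^2/\theta$. If $t_2=-1$ the same bound holds, because $\rho^2/\theta\le1$. ∎

Apply Lemma 8, rescaled to the cylinder of Proposition 10. It gives $|\nabla v|(x_1,0)\le C\theta/\rho$, which is (34). This proves the estimate in Theorem 1.

## 6. Regularity, sharpness and rigidity

**Proof of the estimates in Theorem 2.** On a smaller cylinder, a continuous nonnegative weak solution is the decreasing limit of the positive classical solutions with parabolic boundary data $u+1/i$; see [18]. So we may assume that $u>0$.

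By Proposition 10, the rescaled equation is uniformly parabolic on a cylinder of fixed size at each point. Interior estimates then give
$$|\nabla v|\le Cv^{1-1/\varepsilon},\qquad |v_t|\le Cv^{2-2/\varepsilon},\qquad |\nabla^ju|\le C_j\,(u^\beta)^{1/\beta-j}.$$
Thus $v^{1/\varepsilon}$ is Lipschitz in $x$, and $v^{(2-\varepsilon)/\varepsilon}$ is Lipschitz in $t$. This proves the estimate for $v$.

Write $1/\beta=j+\sigma$ with $0<\sigma\le1$. If $|x-x'|\le c\,u^\beta(x,t)$, use the bound on $\nabla^{j+1}u$ along the segment from $x$ to $x'$. Otherwise $u^\beta\le C|x-x'|$ at both points, and we use the bound on $\nabla^ju$. In both cases
$$|\nabla^ju(x,t)-\nabla^ju(x',t)|\le C|x-x'|^\sigma.$$
This proves the estimate for $u$. ∎

**Sharpness in Theorems 1 and 2.** We have $G_1(x,0)=c|x|^\varepsilon$ with $c>0$, while $G_1(x,-|x|^{2-\varepsilon})=0$. So neither exponent for $v$ can be increased.

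The density of $G_1$ is a constant multiple of $R^{1/\beta}V(|x|/R)^{1/\delta}$, which is not a polynomial. By scaling, its Hölder norms of order greater than $1/\beta$ are unbounded as $R\to0$.

If Theorem 1 held with some $\beta'\in(0,\beta)$, approximation by positive solutions would make $|x|^{\beta'/\beta}$ Lipschitz near $0$. This is false. ∎

**Proof of Theorem 3.** Precompactness follows from Theorem 2 and $v(0,0)=0$.

Take $x_*=0$ and $T=0$. The positive approximations converge smoothly on $\{v>0\}$. So Lemma 9, applied after a fixed rescaling, and Fatou's lemma show that
$$\frac a{r^2}F(\mathcal D^2+\mathcal G^2)\,\mathbf 1_{\{v>0,\ \nabla v\ne0\}}\;dx\,dt$$
is a finite measure in a backward neighbourhood of $(0,0)$. This expression is invariant under the rescaling in the theorem. Hence its mass on any compact subset of $\{t<0\}$ tends to zero along the rescalings.

Let $v_\infty$ be a limit, and let $\Omega=\{t<0,\ v_\infty>0,\ \nabla v_\infty\ne0\}$. The convergence is smooth on $\Omega$, so $H=0$ and $X=0$ there. In particular $r=|x|$. By (19) and (21), $\ell$ is locally constant. Thus $v_\infty=G_\ell$ on each component of $\Omega$, for some $\ell>0$.

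The set $\{t<0,\ G_\ell>0\}$ is connected, and $\nabla G_\ell\neq0$ on it. The component is therefore both open and closed in this set, and so equals it. Any two such sets intersect, so $\Omega$ has at most one component.

If $\Omega$ is nonempty, then $v_\infty$ vanishes on the boundary of the hole. Inside the hole it has zero gradient wherever it is positive. So it vanishes in the hole, and $v_\infty=G_\ell$.

If $\Omega$ is empty, then $v_\infty$ is constant in space, and hence constant by the equation. Since $v_\infty(0,0)=0$, it is zero. ∎

## References

1. S. B. Angenent, D. G. Aronson, *The focusing problem for the radially symmetric porous medium equation*, Comm. PDE 20 (1995), 1217–1240.
2. S. B. Angenent, D. G. Aronson, *Non-axial self-similar hole filling for the porous medium equation*, J. Amer. Math. Soc. 14 (2001), 737–782.
3. D. G. Aronson, *Regularity properties of flows through porous media*, SIAM J. Appl. Math. 17 (1969), 461–467.
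4. D. G. Aronson, O. Gil, J. L. Vázquez, *Limit behaviour of focusing solutions to nonlinear diffusions*, Comm. PDE 23 (1998), 307–332.
5. D. G. Aronson, J. Graveleau, *A selfsimilar solution to the focusing problem for the porous medium equation*, European J. Appl. Math. 4 (1993), 65–81.
6. D. G. Aronson, J. B. van den Berg, J. Hulshof, *Parametric dependence of exponents and eigenvalues in focussing porous media flows*, European J. Appl. Math. 14 (2003).
7. Ph. Bénilan, *Evolution equations and accretive operators*, lecture notes, University of Kentucky, 1981.
8. L. Caffarelli, A. Friedman, *Regularity of the free boundary of a gas flow in an n-dimensional porous medium*, Indiana Univ. Math. J. 29 (1980), 361–391.
9. L. Caffarelli, J. L. Vázquez, N. Wolanski, *Lipschitz continuity of solutions and interfaces of the N-dimensional porous medium equation*, Indiana Univ. Math. J. 36 (1987), 373–401.
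10. J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982), 15–53.
11. E. DiBenedetto, A. Friedman, *Hölder estimates for nonlinear degenerate parabolic systems*, J. Reine Angew. Math. 357 (1985), 1–22.
12. B. Gess, J. Sauer, E. Tadmor, *Optimal regularity in time and space for the porous medium equation*, Anal. PDE 13 (2020), 2441–2480.
13. U. Gianazza, J. Siljander, *Sharp regularity for weak solutions to the porous medium equation*, arXiv:1607.06924.
14. A. Mellet, A. Vasseur, *On the barotropic compressible Navier–Stokes equations*, Comm. PDE 32 (2007), 431–452.
15. E. Pimentel, M. Santos, *Improved regularity for the porous medium equation along zero level-sets*, arXiv:1906.04754.
16. J. Sun, J. Yang, *Hamilton-type gradient estimates for porous medium and fast diffusion equations on Riemannian manifolds for all exponents*, arXiv:2609.31373.
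17. E. Teixeira, J. M. Urbano, *Geometric tangential analysis and sharp regularity for degenerate PDEs*, arXiv:1901.10941.
18. J. L. Vázquez, *The Porous Medium Equation: Mathematical Theory*, Oxford University Press, 2007.
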